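\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Monge's Problem with Distance Cost]
{Monge's Problem with Distance Cost under Nonholonomic Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Monge's original transportation problem, in which the cost is the distance itself, on a large class of complete smooth subriemannian manifolds. An optimal map exists if the initial measure is absolutely continuous and almost no point is the origin of a minimizer which is sharp for two opposite covectors. This covers all 2-generating distributions, generic distributions of every rank at least two, and all bracket generating distributions in dimension at most four, with arbitrary complete metrics. We also prove a needle decomposition: the volume has absolutely continuous conditional measures on the transport rays of every 1-Lipschitz function. We assume neither analyticity nor a measure contraction property. Minimizers may branch and may be strictly abnormal.
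\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ and $\nu$ be probability measures on a metric space $(M,d)$. Monge asked for a Borel map $\varphi:M\to M$ with $\varphi_*\mu=\nu$ which makes
\[
\int_M d(x,\varphi(x))\,d\mu
\]
as small as possible. In this paper $M$ is a manifold and $d$ is a subriemannian distance, so that mass can only move along a distribution.

When $d$ is replaced by $d^2$, the differential of a Kantorovich potential determines the destination of a point. For the distance itself it determines only a geodesic, called a transport ray. Sudakov \cite{Su} proposed to disintegrate $\mu$ along the rays and to solve a one-dimensional problem on each of them. This requires conditional measures without atoms, which is not automatic: a set of positive volume in $\Real^3$ can meet each member of a family of disjoint segments in a single point (see \cite{AKP}). The Euclidean problem was settled in \cite{EG,CFM,TW,Am}, the Riemannian one by Feldman and McCann \cite{FM}, and its Lagrangian version by Bernard and Buffoni \cite{BB}. The same disintegration later became the needle decomposition of Klartag \cite{Kl}. See \cite{AM} for a recent version for a class of extended-real-valued Lagrangians.

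Under nonholonomic constraints, the cost $d^2$ was treated by Ambrosio and Rigot \cite{AR} on the Heisenberg group, and by Agrachev and Lee \cite{AL} when there are no sharp abnormal minimizers. Further cases are in \cite{FR,Ba}. Much less is known for the cost $d$. De Pascale and Rigot \cite{DR} solved the problem on the Heisenberg group. Bianchini and Cavalletti \cite{BC} solved it on non-branching spaces with the measure contraction property, and the needle decomposition is available on essentially non-branching spaces with this property \cite{CM}. These results apply to some subriemannian manifolds, see \cite{BR,Mi}. However, the measure contraction property fails for the Martinet and Engel structures \cite{BoR}, and even for some compact 2-generating structures without abnormal minimizers \cite{RZ}. Moreover, both normal and abnormal geodesics can branch \cite{MR,RST}.

In this paper we solve Monge's problem, and prove the needle decomposition, without either assumption. Following \cite{AL}, a singular path is sharp if the Hessian of the endpoint map has finite Morse index for some nonzero covector $\lambda$. We only exclude minimizers for which this holds for both $\lambda$ and $-\lambda$, and we call them doubly sharp. In particular the distance need not be Lipschitz in charts, even away from the diagonal.

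Sections 2 and 3 contain the background on control systems and on transport rays.

In section 4, we state the existence theorem (Theorem \ref{main}) and the needle decomposition (Theorem \ref{needle}). We reduce them to two facts: almost every point lies on only one ray, and a set of positive volume keeps positive volume when it moves along the rays for a short time. This reduction follows the scheme of \cite{BC}.

In section 5, we prove the first fact. Near a ray which is not doubly sharp, a localized potential is monotone along an open cone of directions, up to a linear function, and so it is differentiable almost everywhere. The relation between large subgradients and abnormal covectors used here appears in the work of Rifford \cite{Ri}.

In section 6, we prove the second fact, which is the main point of the paper. The usual tool is the Lipschitz dependence of a ray on any of its interior points, as in Mather's shortening lemma \cite{Ma}. This is not available along abnormal rays. We prove instead a Lipschitz estimate with respect to boxes which have size $\e$ in the directions that the linearized system can reach, and size $\e^2$ in the others. The estimate also shows that intersecting boxes are comparable, and the volume bound follows by counting them.

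In section 7, we verify the hypothesis for 2-generating and medium-fat distributions, for generic distributions of every rank at least two, and for all distributions of corank one or in dimension at most four (Theorem \ref{classes}). To our knowledge, the existence of an optimal map was open for each of these classes. We then give applications to localization and to cut loci. Structures with doubly sharp minimizers through a set of positive volume remain outside our results, unless their distance is locally Lipschitz off the diagonal.

\bigskip

\section{Background from Optimal Control Theory}

We refer to \cite{AS,ABB} for the facts recalled in this section. Let $M$ be a connected smooth manifold of dimension $n$ without boundary, and let $m$ be a smooth positive measure on $M$. Null sets in $M$ are those of $m$. Let $X_1,\dots,X_k$ be smooth vector fields whose iterated brackets span every tangent space. We write $\Delta^j_x$ for the span at $x$ of the brackets of length at most $j$, and $\Delta=\Delta^1$. For $v\in\Real^k$ put $X_v=\sum v_iX_i$. Consider the control system
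\begin{equation}\label{system}
\dot x(s)=X_{u(s)}(x(s)),\qquad u\in L^2([0,T],\Real^k).
\end{equation}
The distance $d(x,y)$ is the infimum of $\int_0^T|u|\,ds$ over the controls which steer $x$ to $y$. Every subriemannian structure, of constant rank or not, can be written in this way. We always assume that $d$ is complete. Then closed balls are compact and the infimum is attained.

By a \emph{minimizer} we mean a path $\gamma:[0,T]\to M$, with $T>0$, such that $d(\gamma(s),\gamma(s'))=|s-s'|$ for all $s,s'$. It has a unique control with $|u|=1$ almost everywhere, which we call its control.

Let $P^u_{s,s'}$ be the flow of (\ref{system}) from time $s$ to time $s'$. By completeness it is a diffeomorphism of $M$. The map $(x,u)\mapsto P^u_{s,s'}(x)$ is smooth on $M\times L^2$, and it is sequentially continuous when $L^2$ has its weak topology. If $\|\cdot\|$ denotes the $L^2$ norm, then
\begin{equation}\label{energy}
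d(x,P^u_{0,T}(x))\le\int_0^T|u|\,ds\le\tfrac12(\|u\|^2+T).
\end{equation}

It is convenient to keep the final point fixed, so we work with the map $S(y,u)=P^u_{T,0}(y)$. Let $\gamma$ be a path from $x$ to $y$ with control $u$. Put $Y^s_v=(P^u_{s,0})_*X_v$ and $Y^s_i=(P^u_{s,0})_*X_i$, and define
\[
V(s_0,s_1)=\mathrm{span}\{Y^s_i(x)\,|\,s_0\le s\le s_1,\ 1\le i\le k\}\subset T_xM .
\]
The differential of $S$ with respect to the control is
\begin{equation}\label{first}
D_uS(y,u)\,a=-\int_0^TY^s_{a(s)}(x)\,ds,
\end{equation}
and its image is $V(0,T)$. If $\lambda\in T^*_xM$ annihilates this image, then $\Hess_\lambda(a)=\lambda D^2_uS(y,u)(a,a)$ is a bounded quadratic form on $\ker D_uS(y,u)$ which does not depend on the chart. Up to sign, it equals
\begin{equation}\label{second}
\iint_{0\le s<t\le T}\lambda\big([Y^s_{a(s)},Y^t_{a(t)}](x)\big)\,ds\,dt,
\end{equation}
and it is also the Hessian of the usual endpoint map for the covector $(P^u_{T,0})^*\lambda$.

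\begin{defn}
The path $\gamma$ is \emph{doubly sharp} if there is a nonzero covector $\lambda$ annihilating $V(0,T)$ such that both $\Hess_\lambda$ and $-\Hess_\lambda$ have finite Morse index.
\end{defn}

If only one of the two indices is required to be finite, we get the sharp paths of \cite{AL}.

Finally, let $\pi:T^*M\to M$ be the projection and let $H(\lambda)=\frac12\sum_i\lambda(X_i)^2$. Its Hamiltonian flow $e^{s\vec H}$ is complete. A curve $\lambda(s)$ is a trajectory of $\vec H$ if and only if
\begin{equation}\label{normal}
\lambda(s)=(P^u_{s,0})^*\lambda(0),\quad\text{where}\quad u_i(s)=\lambda(s)(X_i).
\end{equation}
In this case we call $u$ the control of the trajectory, and we call its projection normal.

\bigskip

\section{Mass Transport with Distance Cost}

Let $\mu$ and $\nu$ be Borel probability measures on $M$ with finite first moments. A plan is a probability measure on $M\times M$ with marginals $\mu$ and $\nu$. It is optimal if it minimizes $\int d\,d\Pi$ among all plans $\Pi$.

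\begin{prob}\label{Monge}
Find a Borel map $\varphi:M\to M$ such that $(id\times\varphi)_*\mu$ is an optimal plan.
\end{prob}

Such a map solves Monge's problem, and we call it an optimal map. From now on, ``1-Lipschitz'' refers to the distance $d$. We use duality in the following form, see \cite[Theorem 5.10]{Vi}.

\begin{thm}\label{duality}
Optimal plans exist. There is a 1-Lipschitz function $f$ such that a plan is optimal if and only if it is concentrated on $\{(x,y)\,|\,f(x)-f(y)=d(x,y)\}$.
\end{thm}

For any 1-Lipschitz function $f$, consider the closed sets
\[
R^\pm(x)=\{y\,|\,\pm(f(x)-f(y))=d(x,y)\},\qquad R(x)=R^+(x)\cup R^-(x).
\]
The \emph{transport set} is $\mathcal T=\{x\,|\,R(x)\ne\{x\}\}$. An \emph{arc} of $f$ is a minimizer with $f(\gamma(s))=f(\gamma(0))-s$. Every minimizer from $x$ to a point of $R^+(x)$ is an arc. Let $\ell(x)\in[0,\infty]$ be the supremum of $d(x,\cdot)$ on $R^+(x)$. Since balls are compact, the sets $\{\ell\ge T\}$ are closed, and for $T>0$ each of their points is the origin of an arc of length $T$.

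We call $R(x)$ a \emph{ray} if $x\in\mathcal T$ and $|f(y)-f(z)|=d(y,z)$ for all $y,z\in R(x)$. Then $f$ maps $R(x)$ isometrically onto an interval, so it is an arclength parameter on the ray. If $R(x)$ and $R(x')$ are rays and $x'\in R(x)$, then each of them contains the other. Hence
\begin{equation}\label{equiv}
x'\in R(x)\iff R(x')=R(x)\qquad\text{whenever both sets are rays.}
\end{equation}
Distinct rays may still overlap at points $z$ for which $R(z)$ is not a ray.

To label the rays, fix a dense sequence $(a_i)$ in $M$ and put
\[
Q(x)=\big(d(a_i,R(x))\big)_i\in\Real^{\mathbb N}.
\]
The components of $Q$ are lower semicontinuous, so $Q$ is a Borel map. Also, $Q(x)=Q(x')$ if and only if $R(x)=R(x')$.

\bigskip

\section{Existence of Optimal Map}

In sections 4, 5 and 6 we assume that at least one of the following holds.
\begin{enumerate}
\item[(H1)] Almost every point of $M$ is not the origin of a doubly sharp minimizer.
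\item[(H2)] The distance $d$ is locally Lipschitz in charts outside the diagonal.
\end{enumerate}

\begin{thm}\label{main}
Let $\mu$ and $\nu$ be probability measures with finite first moments, and assume that $\mu$ is absolutely continuous with respect to $m$. Then Problem \ref{Monge} has a solution.

If the second moments are finite, then exactly one optimal plan minimizes $\int d^2\,d\Pi$ among the optimal plans, and it is induced by a map.
\end{thm}

\begin{thm}\label{needle}(Needle decomposition)
Let $f$ be a 1-Lipschitz function. There is a Borel set $G\subset\mathcal T$ with $m(\mathcal T\setminus G)=0$ such that $R(x)$ is a ray for every $x\in G$. Let $\mu$ be a finite measure which is absolutely continuous with respect to $m$, and let
\[
\mu|_G=\int\mu_\alpha\,dq(\alpha),\qquad q=Q_*(\mu|_G),
\]
be its disintegration with respect to $Q$. Then, for $q$-almost every $\alpha$, the measure $\mu_\alpha$ is concentrated on one ray and is absolutely continuous with respect to arclength.
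\end{thm}

We deduce these theorems from the next two propositions, which are proved in sections 5 and 6. In both of them $f$ is an arbitrary 1-Lipschitz function.

\begin{prop}\label{unique}
There are a Borel set $D$ of full measure in $\{\ell>0\}$ and a Borel map $D\ni x\mapsto p(x)\in T_x^*M$ with the following property. Every arc starting at $x\in D$ is an initial piece of
\[
\gamma_x(s)=\pi\big(e^{s\vec H}(-p(x))\big),
\]
and its control is the control $u_x$ of this trajectory of $\vec H$.
\end{prop}

\begin{prop}\label{volume}
Let $A\subset D$ be a Borel set with $m(A)>0$. There are a compact set $K\subset A$ and $\tau>0$ such that $p$ is continuous on $K$, $\ell\ge\tau$ on $K$, and
\[
m\big(\{\gamma_x(t)\,|\,x\in K\}\big)>0\qquad\text{for all }t\in(0,\tau).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{needle}]
Apply Proposition \ref{unique} to $f$ and to $-f$, and let $G$ be obtained from $\mathcal T$ by removing the two exceptional null sets. For $x\in G$, each of $R^+(x)$ and $R^-(x)$ is either $\{x\}$ or a single curve on which $f$ is an arclength parameter. If $y\in R^-(x)$ and $z\in R^+(x)$, then $f(y)-f(z)=d(y,x)+d(x,z)\ge d(y,z)$, so equality holds. Thus $R(x)$ is a ray. By (\ref{equiv}), the fibres of $Q|_G$ are the sets $G\cap R(x)$.

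We claim that a Borel set $A\subset G$ is null if $f(A\cap R(z))$ is Lebesgue null in $\Real$ for every $z\in G$. Suppose that $m(A)>0$. After replacing $f$ by $-f$ if necessary, we have $m(A\cap D)>0$. Take $K\subset A\cap D$ and $\tau$ from Proposition \ref{volume}. The compact set
\[
Z=\{(t,\gamma_x(t))\,|\,x\in K,\ 0\le t\le\tau\}\subset\Real\times\mathcal T
\]
has positive product measure. By Fubini's theorem, there is $z\in G$ such that $\{t\,|\,(t,z)\in Z\}$ has positive measure. For each such $t$ there is a point $x\in K\cap R(z)$ with $f(x)=f(z)+t$. This is a contradiction, and the claim is proved.

Choose the probability measures $\mu_\alpha$ to depend on $\alpha$ in a Borel way, and let
\[
A=\Big\{x\in G\ \Big|\ \limsup_{j\to\infty}\,j\,\mu_{Q(x)}\big(\{y\,|\,|f(y)-f(x)|<1/j\}\big)=\infty\Big\}.
\]
The points where a finite measure on $\Real$ has infinite upper density form a Lebesgue null set, and this set carries the singular part of the measure. The first fact and the claim give $m(A)=0$. Hence $\mu_\alpha(A)=0$ for $q$-almost every $\alpha$. The second fact then shows that $f_*\mu_\alpha$ has no singular part.
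\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $f$ from Theorem \ref{duality} and let $\Pi$ be an optimal plan. Since $\mu(\mathcal T\setminus G)=0$, the restriction of $\Pi$ to $(M\setminus G)\times M$ is concentrated on the diagonal. Disintegrate the rest as $\int\Pi_\alpha\,dq(\alpha)$ with respect to $(x,y)\mapsto Q(x)$. For $q$-almost every $\alpha$, the first marginal of $\Pi_\alpha$ is $\mu_\alpha$, and the second marginal $\nu_\alpha$ is concentrated on the same ray.

Let $F_\alpha$ and $N_\alpha$ be the distribution functions of $f_*\mu_\alpha$ and $f_*\nu_\alpha$. We have $N_\alpha\ge F_\alpha$, because $f(y)\le f(x)$ almost everywhere for $\Pi_\alpha$. By Theorem \ref{needle}, $F_\alpha$ is continuous. Therefore the Borel function
\[
h(x)=\inf\{s\,|\,N_{Q(x)}(s)\ge F_{Q(x)}(f(x))\}
\]
satisfies $h_*\mu_\alpha=f_*\nu_\alpha$ and $h\le f$ almost everywhere for $\mu_\alpha$. In particular $h(x)\in f(R^+(x))$ for $\mu$-almost every $x\in G$. Define
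\[
\varphi(x)=\pi\big(e^{(f(x)-h(x))\vec H}(-p(x))\big)
\]
if $x\in G\cap D$ and $-\infty<h(x)<f(x)$, and $\varphi(x)=x$ otherwise. For $\mu$-almost every $x\in G$, this is the point of $R^+(x)$ where $f$ equals $h(x)$. Since $f$ is injective on rays, $\varphi_*\mu_\alpha=\nu_\alpha$. Hence $\varphi_*\mu=\nu$, and $\varphi$ is optimal by Theorem \ref{duality}.

Now assume that the second moments are finite. The optimal plans form a weakly compact convex set, on which $\int d^2\,d\Pi$ is finite and lower semicontinuous. Let $\Pi$ be a minimizer of this functional, and construct $\varphi$ from $\Pi$ as above. On a ray we have $d(x,y)^2=(f(x)-f(y))^2$, and on the real line the monotone coupling is the only optimal one for the quadratic cost. Therefore $\Pi=(id\times\varphi)_*\mu$. The average of two minimizers is again a minimizer, so it is also induced by a map. This forces the two to coincide.
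\end{proof}

\bigskip

\section{Regularity of Potentials}

Under (H1) the function $f$ need not be Lipschitz in charts. We replace it by local functions which take into account only the controls close to a given one. For $z\in M$ and $u\in L^2([0,T],\Real^k)$ put
\[
J(z,u)=f(P^u_{0,T}(z))+\tfrac12(\|u\|^2+T).
\]
By (\ref{energy}) we have $J(z,u)\ge f(z)$. Equality holds if $u$ is the control of an arc starting at $z$.

\begin{prop}\label{support}
Let $\bar u$ be the control of an arc of length $T$ from $\bar x$ to $\bar y$. Assume that the arc is not doubly sharp, or that (H2) holds. Then there are an open neighborhood $O$ of $\bar x$, a number $\eta>0$ and a continuous function $\phi:O\to\Real$, differentiable almost everywhere, such that
\begin{equation}\label{sandwich}
f(z)\le\phi(z)\le J(z,u)\qquad\text{for all }z\in O\text{ and }\|u-\bar u\|<\eta .
\end{equation}
\end{prop}

\begin{proof}
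Under (H2), let $B$ be a compact neighborhood of $\bar y$ which does not contain $\bar x$, and put $\phi(z)=\min_{y\in B}[f(y)+d(z,y)]$. This function is Lipschitz in a chart near $\bar x$, and it satisfies (\ref{sandwich}) for small $O$ and $\eta$. We now assume that the arc is not doubly sharp, and we work in a chart around $\bar x$.

\smallskip
\emph{Step 1: localization.} For $\eta>0$ put
\[
\theta_\eta(u)=T\eta^{-6}\big(\|u-\bar u\|^2-\eta^2\big)_+^3,\qquad
\phi_\eta(z)=\min_u\,[J(z,u)+\theta_\eta(u)].
\]
The function $\theta_\eta$ is convex and $C^2$. Since $f(z)\le J(z,u)$ and $J(z,\bar u)\le f(z)+2T$, only controls with $\|u-\bar u\|\le2\eta$ matter. By weak compactness, the minimum is attained and $\phi_\eta$ is continuous. Clearly $\phi_\eta$ satisfies (\ref{sandwich}).

Let $p$ be a proximal subgradient of $\phi_\eta$ at $z$. This means that, for some $\sigma\ge0$ and all $z'$ near $z$,
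\[
\phi_\eta(z')\ge\phi_\eta(z)+p(z'-z)-\sigma|z'-z|^2 .
\]
Let $u$ attain the minimum at $z$, and put $y=P^u_{0,T}(z)$ and $I_\eta=\frac12\|\cdot\|^2+\theta_\eta$. By the definition of $\phi_\eta$,
\[
\phi_\eta(S(y,u'))-\phi_\eta(z)\le I_\eta(u')-I_\eta(u).
\]
Hence $u'\mapsto I_\eta(u')-p(S(y,u')-z)+\sigma|S(y,u')-z|^2$ has a local minimum at $u$. Let $C_\eta\ge1$ bound the first two derivatives of $I_\eta$ on the ball of radius $2\eta$ around $\bar u$. The first and second order conditions give
\begin{equation}\label{conditions}
\|pD_uS(y,u)\|\le C_\eta,\qquad pD_u^2S(y,u)(a,a)\le C_\eta\|a\|^2
\end{equation}
for all $a\in\ker D_uS(y,u)$.

\smallskip
\emph{Step 2: a pointed cone.} Let $\Lambda$ be the set of unit covectors $\lambda$ at $\bar x$ which annihilate the image of $D_uS(\bar y,\bar u)$, and for which $\Hess_\lambda$ is not positive definite on any subspace of dimension $n+1$. This set is compact. For $\lambda\in\Lambda$, the spectral theorem shows that $\Hess_\lambda\le0$ on a subspace of finite codimension.

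Suppose that $\sum c_i\lambda_i=0$ is a finite sum with $c_i>0$ and $\lambda_i\in\Lambda$. Then $-\lambda_1$ is a positive combination of the other $\lambda_i$, so $\Hess_{\lambda_1}\ge0$ on a subspace of finite codimension. Thus the arc is doubly sharp, contrary to our assumption. Therefore the convex hull of $\Lambda$ does not contain $0$. The vectors on which all elements of $\Lambda$ are negative then form a nonempty open set. Choose a basis $e_1,\dots,e_n$ in this set.

We claim that, for some $\eta>0$ and $L>0$, every proximal subgradient $p$ of $\phi_\eta$ at a point $z$ with $|z-\bar x|<\eta$ satisfies
\begin{equation}\label{onesided}
p(e_i)\le L,\qquad i=1,\dots,n.
\end{equation}
Otherwise there are an index $i$, numbers $\eta_j\to0$, points $z_j\to\bar x$ and proximal subgradients $p_j$ of $\phi_{\eta_j}$ at $z_j$ with $p_j(e_i)\ge jC_{\eta_j}$. We may assume that $p_j/|p_j|\to\lambda$, and then $\lambda(e_i)\ge0$. The corresponding pairs $(y_j,u_j)$ converge strongly to $(\bar y,\bar u)$, and $C_{\eta_j}/|p_j|\to0$. By (\ref{conditions}), $\lambda$ annihilates the image of $D_uS(\bar y,\bar u)$.

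Let $E$ be a subspace of $\ker D_uS(\bar y,\bar u)$ of dimension $n+1$. It contains a unit vector $a_j$ in $\ker D_uS(y_j,u_j)$. A limit point $a$ of these vectors satisfies $\Hess_\lambda(a)\le0$, by (\ref{conditions}). Hence $\lambda\in\Lambda$, which contradicts $\lambda(e_i)\ge0$. This proves the claim.

\smallskip
\emph{Step 3: differentiability.} Fix $\eta$ and $L$ as in the claim, with $\eta$ small, and put $\phi=\phi_\eta$. The functions
\[
\phi^\e(z)=\min_{|z'-\bar x|\le\eta}\Big[\phi(z')+\frac{|z-z'|^2}{2\e}\Big]
\]
are Lipschitz on the ball $|z-\bar x|<\eta/2$, and they converge there uniformly to $\phi$ as $\e\to0$. For small $\e$ the minimum is attained at an interior point $z'$. Then $(z-z')/\e$ is a proximal subgradient of $\phi$ at $z'$, and it equals $d\phi^\e(z)$ whenever this exists. So (\ref{onesided}) gives $\partial_{e_i}\phi^\e\le L$ almost everywhere.

In the linear coordinates defined by the basis $(e_i)$, it follows that $\psi(z)=L\sum z_i-\phi(z)$ is nondecreasing in each variable on an open cube $O$ around $\bar x$. Such a function is differentiable almost everywhere \cite{CC}. Indeed, with $e=\sum e_i$, we have
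\[
\psi(z-re)\le\psi(z')\le\psi(z+re)\qquad\text{if }\max_i|z_i'-z_i|\le r .
\]
By the theorems of Lebesgue and Fubini, $\psi$ has a finite derivative along $e$ at almost every point. At these points its difference quotients are bounded, and Stepanov's theorem applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Let $M_0$ be a Borel set of full measure from which no doubly sharp minimizer starts. Under (H2), take $M_0=M$. For each rational $T>0$, consider the arcs of length $T$ starting in $M_0$ as points $(x,u)$ of the separable space $M\times L^2([0,T],\Real^k)$. By Proposition \ref{support}, all these arcs are covered by countably many open sets
\[
\mathcal N_j=O_j\times\{u\in L^2([0,T_j],\Real^k)\,|\,\|u-\bar u_j\|<\eta_j\},
\]
each with a function $\phi_j$ which satisfies (\ref{sandwich}) on $\mathcal N_j$.

Let $A_j=\{x\in O_j\,|\,\phi_j(x)=f(x)\}$. If an arc $(x,u)$ lies in $\mathcal N_j$, then $x\in A_j$. At a density point of $A_i\cap A_j$ where $\phi_i$ and $\phi_j$ are differentiable, their differentials agree. Let $D$ be the set of $x\in M_0$ with $\ell(x)>0$ such that all the $\phi_j$ with $x\in A_j$ are differentiable at $x$ and have the same differential. Call this differential $p(x)$. The set $D$ is Borel and has full measure in $\{\ell>0\}$, and $p$ is Borel.

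Let $(x,u)\in\mathcal N_j$ be an arc from $x\in D$ to $y$. By (\ref{sandwich}), the function $u'\mapsto\frac12\|u'\|^2-\phi_j(S(y,u'))$ has a local minimum at $u$. Differentiating and using (\ref{first}), we get $u_i(s)=-p(x)(Y^s_i(x))$. By (\ref{normal}), the arc is the projection of $e^{s\vec H}(-p(x))$ and has the same control. An arc of irrational length is the closure of its initial pieces of rational length, so the same holds for it.
\end{proof}

\bigskip

\section{Volume along Transport Rays}

For $x\in D$, let $V_x(s_0,s_1)\subset T_xM$ be the subspace of section 2 for the path $\gamma_x$ and the control $u_x$. Its dimension is a Borel function of $x$. We show that volume cannot collapse at time $t$ if the past and the future of the ray generate the same subspace.

\begin{prop}\label{collapse}
Let $0<t<T$, with $T$ rational. Let $A\subset D\cap\{\ell\ge T\}$ be a Borel set with $m(A)>0$, and assume that $V_x(0,t)=V_x(t,T)$ for all $x\in A$. Then $\{\gamma_x(t)\,|\,x\in A\}$ contains a compact set of positive measure.
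\end{prop}

\begin{proof}[Proof of Proposition \ref{volume}]
Let $x\in A$. The subspace $V_x(0,s)$ increases with $s$, so there is a rational $T\in(0,\ell(x))$ such that it is constant for $0<s\le T$. The vectors $Y_i^s(x)$ are continuous in $s$, so $V_x(0,T)$ is spanned by finitely many of them with $s>0$. Hence $V_x(\tau,T)=V_x(0,T)$ for some rational $\tau\in(0,T)$.

The same pair $(\tau,T)$ works on a Borel subset of $A$ of positive measure. By Lusin's theorem, this subset contains a compact set $K$ of positive measure on which $p$ is continuous. For $x\in K$ and $0<t<\tau$ we have $V_x(0,t)=V_x(0,T)=V_x(t,T)$. Now apply Proposition \ref{collapse} to $K$.
\end{proof}

We now prove Proposition \ref{collapse}. All controls are restricted to $[0,T]$. For $x\in A$ put $V_x=V_x(0,t)=V_x(t,T)=V_x(0,T)$. By countable decomposition and the theorems of Lusin and Egorov, there is a compact set $K\subset A$ of positive measure, contained in a chart, with the following properties.
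\begin{enumerate}
\item The map $p$ is continuous on $K$, and $\dim V_x=r$ is constant on $K$.
\item All the pairs $(x,u_x)$, $x\in K$, lie in one of the sets $\mathcal N_j$ of section 5, with $T_j=T$. We write $\phi=\phi_j$, so that $\phi=f$ on $K$.
\item As $x''\to x$, we have $\phi(x'')=f(x)+p(x)(x''-x)+o(|x''-x|)$, uniformly in $x\in K$.
\end{enumerate}
Note that $r\ge1$. Fix a point $\bar x$ in the support of $m|_K$. To \emph{shrink} $K$ means to intersect it with a small closed ball around $\bar x$, which keeps its measure positive. We use charts around $\bar x$ and $\gamma_{\bar x}(t)$. In this section $\dist$ and $|\cdot|$ are Euclidean, and the constants $C$ and those implied by $O(\cdot)$ do not change when $K$ is shrunk further. They may depend on $t$.

For $x\in K$ put
\[
z_x=\gamma_x(t),\quad y_x=\gamma_x(T),\quad \lambda_x=e^{t\vec H}(-p(x)),\quad W_x=(P^{u_x}_{0,t})_*V_x .
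\]
Let $v_x$ and $w_x$ be the restrictions of $u_x$ to $[0,t]$ and $[t,T]$. Consider the smooth maps $S^-(z,v)=P^v_{t,0}(z)$ and $S^+(y,w)=P^w_{T,t}(y)$, and the linear maps
\[
L_x=D_zS^-(z_x,v_x),\quad B^-_x=D_vS^-(z_x,v_x),\quad B^+_x=D_wS^+(y_x,w_x).
\]
The assumption of the proposition and (\ref{first}) give
\begin{equation}\label{images}
\im B_x^-=V_x=L_xW_x,\qquad \im B^+_x=W_x .
\end{equation}
By (\ref{first}) and (\ref{normal}), we also have
\begin{equation}\label{multipliers}
p(x)L_x=-\lambda_x,\qquad\langle v_x,b\rangle=p(x)B_x^-b,\qquad\langle w_x,a\rangle=-\lambda_xB_x^+a .
\end{equation}
The operators $B_x^\pm$ have constant rank and depend continuously on $x\in K$. Hence they have uniformly bounded right inverses on their images.

For $x,x'\in K$ we write
\[
\xi=z_{x'}-z_x,\qquad\delta=|\xi|+\|u_{x'}-u_x\|,\qquad\kappa=\big|(\lambda_{x'}-\lambda_x)|_{W_x}\big| .
\]

\begin{lem}\label{linear}
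After shrinking $K$, we have $\delta\le C(|\xi|+\kappa)$ and
\begin{equation}\label{tilt}
\dist(\zeta,W_{x'})\le\dist(\zeta,W_x)+C\delta|\zeta|\qquad\text{for all }\zeta\in\Real^n .
\end{equation}
\end{lem}

\begin{proof}
The operator $B_x^+$ is the value at $(z_x,u_x)$ of a smooth map, so $\|B^+_{x'}-B^+_x\|\le C\delta$. Write the orthogonal projection of $\zeta$ to $W_x$ as $B_x^+a$ with $\|a\|\le C|\zeta|$. Comparing it with $B^+_{x'}a\in W_{x'}$ gives (\ref{tilt}).

Next, there is a covector $\beta$ annihilating $W_x$ such that $|\lambda_{x'}-\lambda_x-\beta|=\kappa$. When $\beta$ is transported along $\gamma_x$ by the flow of $u_x$, it annihilates $X_1,\dots,X_k$ on the whole interval $[0,T]$. By (\ref{normal}), the trajectory of $\vec H$ which passes through $(z_x,\lambda_x+\beta)$ at time $t$ therefore has the control $u_x$. The one through $(z_{x'},\lambda_{x'})$ has the control $u_{x'}$. These two points lie in a fixed compact set and are at distance at most $|\xi|+\kappa$. The control of a trajectory depends smoothly on its position at time $t$, so $\|u_{x'}-u_x\|\le C(|\xi|+\kappa)$.
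\end{proof}

The next lemma joins the past of one ray to the future of another. Variations of the controls correct the mismatch only in the directions of $W_x$ and $W_{x'}$. The remaining error is moved to time $0$, where $\phi$ is differentiable.

\begin{lem}\label{exchange}
There is a constant $C$ such that, for each $\omega\in(0,1)$, the following holds after shrinking $K$. For all $x,x'\in K$ and all $\zeta\in W_x$ which are small enough, uniformly in $x$ and $x'$,
\begin{multline}\label{exch}
f(x')-f(x)+\lambda_{x'}(\xi)-(\lambda_{x'}-\lambda_x)(\zeta)\\
\le C(|\zeta|+|\xi|)^2+\omega\dist(\zeta-\xi,W_{x'}).
\end{multline}
\end{lem}

\begin{proof}
Put $s=|\zeta|+|\xi|$. Write $\zeta-\xi=\zeta'+\zeta''$, where $\zeta'\in W_{x'}$ and $\zeta''$ is orthogonal to $W_{x'}$. By (\ref{images}), there are variations $a$ and $b$ of norm $O(s)$ such that
\[
B_x^+a=\zeta,\qquad B^-_{x'}b=-L_{x'}\zeta' .
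\]
Let $z=S^+(y_x,w_x+a)$ and $x''=S^-(z,v_{x'}+b)$. Taylor's formula gives
\[
z-z_{x'}=\zeta-\xi+O(s^2),\qquad x''-x'=L_{x'}\zeta''+O(s^2).
\]

The control equal to $v_{x'}+b$ on $[0,t]$ and to $w_x+a$ on $[t,T]$ steers $x''$ to $y_x$. If $K$ and $\zeta$ are small, then $x''$ and this control form a pair close to $(\bar x,u_{\bar x})$, so the pair lies in $\mathcal N_j$. We have $f(y_x)=f(x)-T$ and $\|v_{x'}\|^2+\|w_x\|^2=T$. Hence (\ref{sandwich}) and (\ref{multipliers}) give
\begin{align*}
\phi(x'')&\le f(x)+\langle v_{x'},b\rangle+\langle w_x,a\rangle+O(s^2)\\
&=f(x)+\lambda_{x'}(\zeta')-\lambda_x(\zeta)+O(s^2).
\end{align*}
On the other hand, if $s$ is small enough in terms of $\omega$, then property (3) at $x'$ and (\ref{multipliers}) give
\[
\phi(x'')\ge f(x')-\lambda_{x'}(\zeta'')-\omega|\zeta''|-Cs^2 .
\]
The two inequalities together give (\ref{exch}).
\end{proof}

For $x\in K$ and $\zeta\in\Real^n$ define
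\[
|\zeta|_x=|\zeta|+\dist(\zeta,W_x)^{1/2},\qquad|\zeta|^0_x=|\zeta|+\dist(\zeta,V_x)^{1/2}.
\]

\begin{lem}\label{lipschitz}
After shrinking $K$, we have $\delta\le C|\xi|_x$ and $|x'-x|_x^0\le C|\xi|_x$ for all $x,x'\in K$.
\end{lem}

\begin{proof}
Let $\e>|\xi|_x$ be small. Such numbers exist for all $x,x'$ once $K$ is small. Choose $\zeta\in W_x$ with $|\zeta|=2\e$ and $(\lambda_{x'}-\lambda_x)(\zeta)=-2\e\kappa$. Add to (\ref{exch}) the same inequality with $x$ and $x'$ interchanged and with $\zeta=0$. The values of $f$ cancel, and we get
\[
(\lambda_{x'}-\lambda_x)(\xi-\zeta)\le C\e^2+\omega\dist(\zeta-\xi,W_{x'})+\omega\dist(\xi,W_x).
\]
Since $|\xi|\le\e$ and $\dist(\xi,W_x)\le\e^2$, the left side is at least $2\e\kappa-\e\kappa-C\e^2$. By (\ref{tilt}), the right side is at most $C\e^2+C\omega\e\delta$. Hence $\kappa\le C\e+C\omega\delta$, and Lemma \ref{linear} gives
\[
\delta\le C\e+C\omega\delta .
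\]
The constant $C$ does not depend on $\omega$, so we may fix $\omega$ with $C\omega\le1/2$. Letting $\e$ decrease to $|\xi|_x$ proves the first estimate.

Since $x=S^-(z_x,v_x)$ and $x'=S^-(z_{x'},v_{x'})$, we have
\[
x'-x=L_x\xi+B_x^-(v_{x'}-v_x)+O(\delta^2).
\]
The second estimate follows from the first one and (\ref{images}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{collapse}]
For $x\in K$ and $\e>0$ consider the boxes
\[
\mathcal B_x(\e)=\{z_x+\zeta\,|\,|\zeta|_x\le\e\},\qquad
\mathcal B^0_x(\e)=\{x+\zeta\,|\,|\zeta|^0_x\le\e\}.
\]
For $\e\le1$, both have Lebesgue measure comparable to $\e^{2n-r}$, uniformly in $x$.

Suppose that $\mathcal B_x(\e)$ meets $\mathcal B_{x'}(\e)$. Then $\xi=\zeta_1-\zeta_2$ with $|\zeta_1|_x\le\e$ and $|\zeta_2|_{x'}\le\e$. Using (\ref{tilt}) with $x$ and $x'$ interchanged, and then Lemma \ref{lipschitz}, we get
\[
|\xi|_x\le2\e+(2\e^2+C\e\delta)^{1/2}\le2\e+(2\e^2+C\e|\xi|_x)^{1/2}.
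\]
Hence $|\xi|_x\le C\e$. By Lemma \ref{lipschitz} again, $x'\in\mathcal B^0_x(C\e)$.

Let $\e$ be small, and choose a maximal family of pairwise disjoint boxes $\mathcal B_{x_i}(\e)$ with $x_i\in K$. It is finite. Every box $\mathcal B_{x'}(\e)$ meets one of them, so the boxes $\mathcal B^0_{x_i}(C\e)$ cover $K$. Let $K_t$ be the compact set $\{z_x\,|\,x\in K\}$. Writing $\mathrm{vol}$ for Lebesgue measure in the charts, we obtain
\[
\mathrm{vol}(K)\le C\sum_i\mathrm{vol}(\mathcal B_{x_i}(\e))\le C\,\mathrm{vol}\{z\,|\,\dist(z,K_t)\le\e\}.
\]
Letting $\e\to0$ gives $0<\mathrm{vol}(K)\le C\,\mathrm{vol}(K_t)$.
\end{proof}

\begin{rem}
If $M$ and the fields $X_i$ are real analytic, then $s\mapsto Y^s_i(x)$ is analytic along $\gamma_x$. So $V_x(s_0,s_1)$ is the same for all $s_0<s_1$, and Proposition \ref{collapse} applies at every time. Thus the map $x\mapsto\gamma_x(t)$ on $D\cap\{\ell>t\}$ pulls null sets back to null sets. In this case the transport density
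\[
\int_0^\infty\big(x\mapsto\gamma_x(t)\big)_*\big(\mu|_{\{d(x,\varphi(x))>t\}}\big)\,dt
\]
of the map in Theorem \ref{main} is absolutely continuous.
\end{rem}

\bigskip

\section{Applications: Classes of Subriemannian Manifolds}

Condition (H1) can be checked by computing brackets. The following is what the Goh and generalized Legendre conditions of \cite{ASa} give when they hold for both $\lambda$ and $-\lambda$. A direct proof is in the appendix.

\begin{prop}\label{brackets}
Let a path with control $u$ be doubly sharp for the covector $\lambda$, and let $\lambda(s)=(P^u_{s,0})^*\lambda$. Then $\lambda(s)$ annihilates $\Delta^2$ for all $s$. For almost all $s$, it also annihilates $[X_i,[X_{u(s)},X_j]]$ for all $i$ and $j$.
\end{prop}

Suppose that $\Delta$ has constant rank. For $v\in\Delta_x$ choose $w$ with $X_w(x)=v$, and put
\[
E_x(v)=\Delta^2_x+\mathrm{span}\{[X_i,[X_w,X_j]](x)\,|\,1\le i,j\le k\}.
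\]
This subspace depends only on $\Delta$ and $v$. By the Jacobi identity, it contains the vectors $[X_w,[X_i,X_j]](x)$. If the rank is two and $v\ne0$, then $E_x(v)=\Delta^3_x$.

\begin{thm}\label{classes}
Let $\Delta$ be a smooth bracket generating distribution of constant rank, with any complete smooth subriemannian metric. Condition (H1), and hence Theorems \ref{main} and \ref{needle}, hold in each of the following cases.
\begin{enumerate}
\item $\Delta^2_x=T_xM$ for almost every $x$. In this case the rank may also vary.
\item For almost every $x$, we have $E_x(v)=T_xM$ for all nonzero $v\in\Delta_x$. This includes medium-fat distributions, and distributions of rank two with $\Delta^3=TM$.
\item $\Delta$ has corank one, or $\dim M\le4$.
\item $\Delta$ belongs to a certain open and dense set, for the Whitney $C^\infty$ topology, of distributions of any given rank $r\ge2$.
\end{enumerate}
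\end{thm}

\begin{proof}
Case (1) follows from Proposition \ref{brackets} at $s=0$. In case (2), the condition is open in $x$, because the unit sphere of $\Delta_x$ is compact. So it holds along an initial piece of any minimizer starting at a point where it holds. By Proposition \ref{brackets}, such a minimizer is not doubly sharp.

For (3), we first show that the set where $\dim\Delta^j_x=\dim\Delta^{j+1}_x=l<n$ is null for all $j$ and $l$. Suppose that $x$ is a density point of this set which belongs to it. Choose brackets $Z_1,\dots,Z_l$ of length at most $j$ which form a basis of $\Delta^j_x$, and complete them to a local frame $Z_1,\dots,Z_n$. Let $\mathcal M$ be the module of vector fields whose last $n-l$ components in this frame vanish to infinite order at $x$. A smooth function which vanishes on a set with density point $x$ vanishes to infinite order at $x$. Hence $\mathcal M$ contains all brackets of length at most $j+1$. In particular it contains $[X_i,Z_1],\dots,[X_i,Z_l]$, so it is stable under bracketing with each $X_i$. Then $\mathcal M$ contains all iterated brackets, which contradicts $l<n$.

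Thus, at almost every point, $\dim\Delta^j_x$ increases strictly until it reaches $n$. If the corank is at most one, we are in case (1). If $n\le4$, the only other possibility is rank two in dimension four. Then $\Delta^3_x=T_xM$ almost everywhere, and we are in case (2).

For (4) we use the theorem of Chitour, Jean and Tr\'elat \cite[Theorem 2.4]{CJT}. For an open and dense set of distributions of rank $r\ge2$, every nontrivial singular path has corank one and is of minimal order. So its abnormal lift $\lambda(s)$ is unique up to a factor, and satisfies the following at almost every time when the velocity is nonzero. Let $F_1,\dots,F_r$ be a local frame of $\Delta$. If $r$ is odd, the Goh matrix $(\lambda(s)[F_i,F_j])$ has rank $r-1$. If $r$ is even, it has rank $r-1$ after adding one row, made of the Poisson brackets of its Pfaffian with the functions $\lambda(F_j)$. For $r\ge3$ it follows that $\lambda(s)$ does not annihilate $\Delta^2$. For $r=2$ the added row is $(\lambda(s)[[F_1,F_2],F_j])_j$ up to sign, so $\lambda(s)$ does not annihilate $\Delta^3$. In both cases Proposition \ref{brackets} shows that no minimizer is doubly sharp.
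\end{proof}

In particular, Monge's problem is solvable on the Martinet, Engel and Cartan structures, and on the manifolds of \cite{RZ}. We give two more consequences of Theorem \ref{needle}. In both of them we assume (H1) or (H2).

\begin{cor}(Localization)
Let $g\in L^1(m)$ satisfy $\int g\,dm=0$ and $\int|g|\,d(x_0,\cdot)\,dm<\infty$ for some point $x_0$. There are a Borel set $G$, outside which $g=0$ almost everywhere, and a decomposition $m|_G=\int m_\alpha\,dq(\alpha)$ with the following properties. The measures $m_\alpha$ are carried by pairwise disjoint subsets of minimizing geodesics, they are absolutely continuous with respect to arclength, and $\int g\,dm_\alpha=0$ for $q$-almost every $\alpha$.
\end{cor}

\begin{proof}
We may assume that $g_+m$ and $g_-m$ are probability measures. Let $f$ be their potential and let $\Pi$ be an optimal plan. Apply Theorem \ref{needle} to a probability measure $hm$ with $h>0$, and divide the conditional measures by $h$ to get $m_\alpha$.

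The marginals of $\Pi$ are mutually singular and absolutely continuous. So $\Pi$-almost every pair $(x,y)$ satisfies $x\ne y$ and $x,y\in G$. Hence $g=0$ almost everywhere outside $G$. By (\ref{equiv}), these pairs also satisfy $Q(x)=Q(y)$. Therefore $g$ has integral zero on $G\cap Q^{-1}(B)$ for every Borel set $B$, which gives the last assertion.
\end{proof}

\begin{cor}(Cut loci)
Let $N\subset M$ be any nonempty closed set. Almost every $x\notin N$ is joined to $N$ by a unique minimizer of length $d(x,N)$. This minimizer is normal, and it extends beyond $x$ as a shortest path to $N$.
\end{cor}

\begin{proof}
These minimizers are arcs of $f=d(\cdot,N)$, so uniqueness and normality follow from Proposition \ref{unique}. The set of $x\in G$ with $R^-(x)=\{x\}$ meets each ray in at most one point. By Theorem \ref{needle}, it is null.
\end{proof}

\begin{rem}
Condition (H1) does not hold for every distribution. In the free Carnot group of rank three and step three, consider the integral curves of $X_1$. They are minimizers, and they pass through every point. The form (\ref{second}) vanishes on them if $\lambda$ is a nonzero covector which annihilates $\Delta^2$ and all brackets containing $X_1$. So they are doubly sharp. We have not proved anything about Monge's problem on this group.
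\end{rem}

\bigskip

\section{Appendix}

Here we prove Proposition \ref{brackets}. Let $x$ be the origin of the path. Since $\lambda$ annihilates $V(0,T)$, the covector $\lambda(s)$ annihilates $\Delta$. Put
\[
g_{ij}(s,t)=\lambda\big([Y_i^s,Y_j^t](x)\big).
\]
On the whole of $L^2$, the form (\ref{second}) is given by the selfadjoint operator with matrix kernel $\frac12\sgn(t-s)\,g(s,t)$. The form has finite positive and negative indices on a subspace of finite codimension, so this operator has finite rank $N$.

Fix $s_0\in[0,T)$ and a small $h>0$. By restriction and rescaling, the operator on $L^2([0,1],\Real^k)$ with kernel
\begin{equation}\label{rescaled}
\sgn(t-s)\,g(s_0+hs,s_0+ht)
\end{equation}
has rank at most $N$. This bound passes to limits in norm. Letting $h\to0$, we see that the kernel $\sgn(t-s)\,g(s_0,s_0)$ has finite rank. The scalar kernel $\sgn(t-s)$ defines an injective operator, so $g(s_0,s_0)=0$. This says that $\lambda(s_0)$ annihilates all $[X_i,X_j]$, and by continuity the same holds at $s_0=T$.

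We have $\frac{d}{dt}Y_j^t=(P^u_{t,0})_*[X_{u(t)},X_j]$. Since $g(s,s)=0$, it follows that
\[
g_{ij}(s,t)=\int_s^t\lambda\big([Y^s_i,(P^u_{\sigma,0})_*[X_{u(\sigma)},X_j]](x)\big)\,d\sigma .
\]
Let $s_0$ be a Lebesgue point of $u$, and put $c_{ij}=\lambda(s_0)([X_i,[X_{u(s_0)},X_j]])$. After division by $h$, the kernels (\ref{rescaled}) converge uniformly to $|t-s|\,c$. The scalar kernel $|t-s|$ also defines an injective operator, as one sees by differentiating twice. Hence $c=0$. \qed

\end{document}
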